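\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[a4paper,margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{externalinput}[theorem]{External input}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,d}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\bt}{\mathbf t}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
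\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MA}{MA}

\title[Bochner--Riesz means for smooth convex bodies]{Bochner--Riesz means and square functions for smooth convex bodies in arbitrary dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove the Bochner--Riesz conjecture for every smooth convex body in $\R^n$, with no assumption on the curvature or the type of its boundary. For every smooth convex hypersurface we also prove the reverse square function estimate at $p=2n/(n-1)$ and $\ell^2$ decoupling at $p=2(n+1)/(n-1)$. The analytic step is Temur's comparison of coherent and diagonal currents, carried out for many different paraboloids at once. The geometric step reduces a convex polynomial to such families.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$, and let $\Omega\subset\R^n$ be a bounded convex open set that contains the origin and has $C^\infty$ boundary. Its gauge is
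\[
 \rho_\Omega(\xi)=\inf\{s>0:\xi\in s\Omega\}.
\]
The principal curvatures of $\partial\Omega$ are allowed to vanish, to finite or infinite order, on sets of any shape.

\begin{theorem}[Bochner--Riesz estimate]\label{thm:BR}
Let $1\le p\le\infty$ and
\begin{equation}\label{eq:range}
 \lambda>\max\left\{0,\ n\left|\frac1p-\frac12\right|-\frac12\right\}.
\end{equation}
Then $(1-\rho_\Omega)_+^\lambda$ is a Fourier multiplier on $L^p(\R^n)$.
\end{theorem}

The theorem rests on a square function estimate. Put $m=n-1$, and let $\phi$ be smooth and convex on a neighborhood of the closed unit ball $\mathbb B\subset\R^m$. Call a convex set $\theta\subset\mathbb B$ \emph{$\delta$-flat} if $\phi$ is within $\delta$ of an affine function on $\theta$. A finite family of $\delta$-flat sets has \emph{multiplicity at most $M$} if no $\delta$-flat set meets more than $M$ of its members. Write
\[
 p_n=\frac{2n}{n-1},\qquad p_n^*=\frac{2(n+1)}{n-1}.
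\]

\begin{theorem}[Square function and decoupling estimates]\label{thm:SF}
Let $\eps>0$ and $0<\delta<1$. Let $\{\theta\}$ be a family of $\delta$-flat sets of multiplicity at most $M$, and let $f_\theta$ be Schwartz functions on $\R^n$ with Fourier support in
$\{(\xi,\omega):\xi\in\theta,\ |\omega-\phi(\xi)|\le\delta\}$. Then
\begin{align}
 \Big\|\sum_\theta f_\theta\Big\|_{p_n}
 &\le C_{\phi,\eps}M^{1/2}\delta^{-\eps}
 \Big\|\Big(\sum_\theta|f_\theta|^2\Big)^{1/2}\Big\|_{p_n},\label{eq:SF}\\
 \Big\|\sum_\theta f_\theta\Big\|_{p_n^*}
 &\le C_{\phi,\eps}M^{1/2}\delta^{-\eps}
 \Big(\sum_\theta\|f_\theta\|_{p_n^*}^2\Big)^{1/2}.\label{eq:dec}
\end{align}
Moreover, $\mathbb B$ can be covered by such a family with $M\le C_{\phi,\eps}\delta^{-\eps}$.
\end{theorem}

If $\nabla^2\phi$ is positive definite, the usual caps of diameter $c\sqrt\delta$ have bounded multiplicity. In general the flat sets vary in size, shape and orientation.

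\subsection{Earlier work and the origin of the method}
In the plane, Theorem~\ref{thm:BR} is due to Carleson and Sj\"olin \cite{CS} for the disc and to Sj\"olin \cite{Sj} for smooth curves. C\'ordoba \cite{Co} gave the proof by square functions, and Seeger and Ziesler \cite{SZ} treated all planar convex domains. For $n\ge3$ and positive curvature, partial ranges were known; see \cite{GHI} and its references. The October 2026 OpenAI manuscript on local smoothing \cite{OAI} settles the case of the ball in every dimension; see also \cite{Wang}. Temur \cite{Te} deduced from its internal estimates the square function estimate for cones and elliptic quadrics, and left other surfaces open. We know of no result in the literature that gives \eqref{eq:range} or \eqref{eq:SF} for general smooth convex bodies when $n\ge3$.

For positive curvature, \eqref{eq:dec} is the theorem of Bourgain and Demeter \cite{BD}. Decoupling with vanishing curvature was studied in \cite{BDK} and proved for smooth surfaces in $\R^3$ by Li and Yang \cite{LY}; see also \cite{GMO}. The new range in \eqref{eq:dec} is $n\ge4$.

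We take the following from earlier work. Gaussian quaternionic currents and their superharmonic Monge--Amp\`ere energy come from \cite{OAI}, which we know through the account in \cite{Te}. The main idea comes from \cite{Te}: a sum of currents is a current, so a coherent sum and its square function can be compared at auxiliary radius one and then transported to small radius. The variational estimates follow standard pluripotential theory \cite{BBGZ}. Repeated approximation by quadrics goes back to Pramanik and Seeger \cite{PS}, and the reduction to polynomials of high degree is used in \cite{LY}.

We need the currents for the Schr\"odinger equation, and on a torus, so we construct them in full. No statement of \cite{OAI} or \cite{Te} is assumed.

\subsection{The proof}
Decoupling can be iterated one piece at a time. A square function estimate cannot, because after the first step all pieces sit inside a single $L^p(\ell^2)$ norm, and each is close to a different paraboloid. Randomization only handles a common paraboloid. Our first observation is that the currents of all paraboloids live on the same quaternionic space and can be added. This gives a square function estimate for an arbitrary family of paraboloids, with logarithmic loss (Theorem~\ref{thm:family}).

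The second ingredient is geometric. We replace $\phi$ locally by a convex polynomial and subdivide through a bounded number of scales. Each cell records $k$ directions in which the Hessian is nondegenerate and almost constant. Convexity separates these variables from the rest. Where the remaining Hessian is small, the graph is close to boundedly many quadrics, and Theorem~\ref{thm:family} applies. Elsewhere we subdivide at a small polynomial cost, and $k$ increases. That cost is paid at most $m$ times.

\section{Notation}
Put $q=p_n/2=1+1/m$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. For a finite family, $\|(f_j)\|_p$ denotes the $L^p$ norm of $(\sum_j|f_j|^2)^{1/2}$. We write
\[
 f(x,t)=\int e^{-i(x\cdot\xi-t\omega)}\widehat f(\xi,\omega)\dd\xi\dd\omega .
\]
This differs from the usual convention by a reflection and a constant, which affect none of our statements.

A \emph{box kernel of size $R$} is a function $K(x)=|\det A|\langle Ax\rangle^{-n-1}$ on $\R^n$ with $\|A^{\pm1}\|\le R$. Let $\beta$ range over a bounded subset of $C_c^\infty(\R^n)$, and let $B$ be an affine map whose linear part and its inverse have norm at most $R$. Parseval's identity for Fourier series and Cauchy--Schwarz give
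\begin{equation}\label{eq:lattice}
 \sum_{c\in\Z^n}|\beta(BD-c)f|^2\lesssim K*|f|^2
\end{equation}
for a box kernel $K$ of size $R$. In particular this bounds a single term.

For polynomials of bounded degree, a bound on a fixed ball is equivalent to a bound on the coefficients. We use this without comment.

\section{Preliminaries}
We import three published results.

\subsection{The quaternionic Monge--Amp\`ere equation}
Identify $\HH^m$ with $\R^{4m}$. Let $(e_0,e_1,e_2,e_3)=(1,\qi,\qj,\qk)$, and let $R_\alpha$ be right multiplication by $e_\alpha$. For a real symmetric matrix $B$ put
\[
 B^\sharp=\frac14\sum_\alpha R_\alpha^TBR_\alpha .
\]
If $B=B^\sharp$, then $B$ commutes with each $R_\alpha$ and its eigenvalues have multiplicities divisible by four. Fix $\gamma>0$. A smooth real function $u$ is \emph{admissible} if $\mathsf G_u=\gamma\Id+(\nabla^2u)^\sharp$ is positive definite. We then put
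\[
 \MA(u)=(\det\mathsf G_u)^{1/4},\qquad
 \mathsf C_u=\tfrac14\MA(u)\,\mathsf G_u^{-1}.
\]
Thus $\MA(u)$ is the Moore determinant of $\mathsf G_u$, and its linearization is $\mathsf C_u:\nabla^2$.

\begin{externalinput}[Alesker \cite{Al03,Al13}]\label{in:MA}
The linearization is formally self-adjoint. Equivalently, $\mathsf C_u$ is divergence free, and the linearization equals $\dv(\mathsf C_u\nabla\,\cdot\,)$. On the torus $\HH^m/\ell\Z^{4m}$, every smooth positive function with mean $\gamma^m$ equals $\MA(u)$ for an admissible $u$, unique up to a constant.
\end{externalinput}

\subsection{Near-critical values}
\begin{externalinput}[Yomdin \cite{Yo,YC}]\label{in:Yomdin}
Let $g$ be a polynomial of degree at most $d$ on $\R^l$. The image under $g$ of $\{|\zeta|\le\varrho,\ |\nabla g(\zeta)|\le\kappa\}$ can be covered by $C(l,d)$ intervals of length $\kappa\varrho$.
\end{externalinput}

\subsection{Decoupling for the paraboloid}
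This input is used only for \eqref{eq:dec}.
\begin{externalinput}[Bourgain--Demeter \cite{BD}]\label{in:BD}
Let $c$ range over a $1$-separated subset of $B(0,R)\subset\R^m$, and let $\widehat f_c$ be supported in $\{|\xi-c|\le C_0,\ |\omega-|\xi|^2/2|\le C_0\}$. Then
$\|\sum f_c\|_{p_n^*}\lesssim_{\eps,C_0}R^\eps(\sum\|f_c\|_{p_n^*}^2)^{1/2}$.
\end{externalinput}

\section{Currents and their energies}
\subsection{Currents}
The base variable is $\bt=(T,\tau)\in\R^3$, where $\tau=\tau_1\qi+\tau_2\qj$ and $s=|\tau|$. Put $(\partial_0,\partial_1,\partial_2,\partial_3)=(\partial_T,\partial_{\tau_1},\partial_{\tau_2},0)$. The fiber variable is
\[
 Z=X+P\in\R^{3m},\qquad P=P_1\qi+P_2\qj,\qquad X,P_1,P_2\in\R^m .
\]
Functions of $Z$ are regarded as functions on $\HH^m$ independent of the $\qk$-component. The operators $\nabla$ and $\dv$ act in the fiber.

A \emph{current} on a connected open set of the base is a triple $(\mu,J,S)$ of smooth functions, Schwartz in $Z$ locally uniformly in $\bt$. The density $\mu$ is nonnegative, $J$ takes values in $\HH^m$, and $S=S^\sharp\ge0$. We require
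\begin{equation}\label{eq:current}
 \partial_\alpha\mu+\dv(Je_\alpha)=0,\qquad
 \Delta_{\bt}\mu=\dv\dv S,\qquad
 \sum_\alpha Je_\alpha\otimes Je_\alpha\le\mu S .
\end{equation}
By Cauchy--Schwarz, sums of currents are currents, and so are their convolutions in $Z$ with nonnegative bumps. A real matrix $A\in GL_m(\R)$ commutes with each $R_\alpha$. Hence
\begin{equation}\label{eq:push}
 |\det A|^{-2}\,(\mu,\,AJ,\,ASA^T)(\bt,A^{-1}Z)
\end{equation}
is again a current; here $\det A$ is the $m\times m$ determinant.

The mass $\int\mu\dd Z$ is independent of $\bt$. Fix a constant $\Gamma$, as large as the finitely many currents and barriers in a given argument require. Put $\gamma=\Gamma\ell^{-3}$. We will let $\ell\to\infty$, and $o(1)$ refers to this limit, locally uniformly in $\bt$. Periodize the current on $(\R/\ell\Z)^{3m}$, and add a positive constant to its density so that the mass becomes $\Gamma^m$. The new density $\bar\mu$ has mean $\gamma^m$, and \eqref{eq:current} still holds. Define the \emph{energy}
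\begin{equation}\label{eq:energy}
 \cF=\max_{v\text{ admissible}}\Big\{E(v)-\int v\bar\mu\Big\},\qquad
 E(v)=\int_0^1\!\!\int v\MA(\theta v)\dd Z\dd\theta .
\end{equation}
By External input~\ref{in:MA}, $E$ is concave with derivative $\MA$. The maximizer is therefore the solution $u$ of $\MA(u)=\bar\mu$, which is independent of the $\qk$-component by uniqueness. Testing with $v=0$ gives $\cF\ge0$.

\subsection{Superharmonicity}
\begin{lemma}[Energy inequality]\label{lem:super}
We have $\Delta_{\bt}\cF\le\gamma\int\tr S=o(1)$.
\end{lemma}
\begin{proof}
Normalize $u$ to have mean zero. It is smooth in $\bt$ by the implicit function theorem. Put $u_\alpha=\partial_\alpha u$. Since $u$ is the maximizer, $\partial_\alpha\cF=-\int u\,\partial_\alpha\bar\mu$. Differentiate again and use the second equation in \eqref{eq:current} and $S=S^\sharp$:
\[
 \Delta_{\bt}\cF=\gamma\int\tr S-\int\mathsf G_u:S+Q,\qquad
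 Q=-\sum_\alpha\int u_\alpha\,\partial_\alpha\bar\mu .
\]
Put $V=\sum_\alpha R_\alpha^T\nabla u_\alpha$. The first equation in \eqref{eq:current} gives $Q=-\int V\cdot J$. The equation $\partial_\alpha\bar\mu=\dv(\mathsf C_u\nabla u_\alpha)$ gives
\[
 Q=\sum_\alpha\int\mathsf C_u\nabla u_\alpha\cdot\nabla u_\alpha=\int\mathsf C_uV\cdot V .
\]
The cross terms in the last integral vanish, because $\mathsf C_uR_\alpha R_{\alpha'}^T$ is antisymmetric and divergence free for $\alpha\ne\alpha'$. Cauchy--Schwarz applied to these two formulas yields
\[
 Q\le\int\mathsf C_u^{-1}J\cdot J
 =\int\frac1{\bar\mu}\sum_\alpha\mathsf G_u(Je_\alpha)\cdot Je_\alpha
 \le\int\mathsf G_u:S.\qedhere
\]
\end{proof}

\subsection{Estimates on a fixed fiber}
For small $r>0$ put
\[
 L=\log(1/r),\qquad \cW(Z)=r\langle Z\rangle^{-5m},\qquad
 \mathcal K=\{|X|\le1/r,\ |P|\le20r\}.
\]

\begin{lemma}[Size and monotonicity]\label{lem:size}
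At a fixed base point the following hold, up to additive errors $o(1)$.
\begin{enumerate}
\item[(a)] $r^2\int(\min_{B(Z,r)}\mu)^q\dd Z\lesssim\cF$.
\item[(b)] If $\mu\lesssim r^{-2m}\rho(X)\1_{\mathcal K}+\cW$ with $0\le\rho\le r^{-C}$, then $\cF\lesssim L^2\|\rho\|_q^q+r$.
\item[(c)] If $\mu\lesssim\Lambda\mu'+\cW$, where $\Lambda\ge1$ and $\mu'$ is the density of a current with energy $\cF'$, then $\cF\lesssim\Lambda^2\cF'+r$.
\end{enumerate}
The implied constants do not depend on $\Gamma$ or $\ell$.
\end{lemma}
\begin{proof}
\textbf{An equivalent energy.} Normalize $\max u=0$, and put $\cI=\int(-u)\bar\mu$. Since $\Delta u\ge-4m\gamma$, the Green function of the torus shows that $-u$ has mean $O(\gamma\ell^2)$. Thus a density of size $O(\ell^{-3m})$ pairs with $u$ to give $o(1)$. This lets us discard the added constant and everything coming from $|Z|>\ell/4$.

Let $F(\theta)=\int(-u)\MA(\theta u)$. Then $F(0)=o(1)$, $F(1)=\cI$, and
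\[
 F'(\theta)=\int\mathsf C_{\theta u}\nabla u\cdot\nabla u\ge0,\qquad
 \cF=\int_0^1\theta F'(\theta)\dd\theta .
\]
For $\theta\in[0,1]$ and $\theta'\in[1/4,3/4]$ we have $\mathsf G_{\theta u}\le4\mathsf G_{\theta'u}$. Simultaneous diagonalization gives $\mathsf C_{\theta u}\le4^{m-1}\mathsf C_{\theta'u}$, and so $F'(\theta)\lesssim F'(\theta')$. Consequently
\begin{equation}\label{eq:equiv}
 \cF\le\cI\lesssim\cF+o(1),\qquad F(\theta)\lesssim\theta\cI+o(1).
\end{equation}

\textbf{The lower bound.} The arithmetic--geometric mean inequality gives $\Delta u\ge4m(\bar\mu^{1/m}-\gamma)$. Since $u\le0$, the maximum principle on $B(Z,r)$ gives
\[
 -u(Z)\gtrsim r^2\big(\min\nolimits_{B(Z,r)}\bar\mu^{1/m}-\gamma\big).
\]
Integration against $\bar\mu$ proves (a).

\textbf{A barrier inequality.} For admissible $v,w$ we have $\MA(w)-\MA(v)=\dv(\mathsf C\nabla(w-v))$ with $\mathsf C>0$. Testing against increasing functions of $w-v$ shows that
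\[
 \int_{\{v<w\}}\MA(w)\le\int_{\{v<w\}}\MA(v).
\]
Suppose $-B\le w\le0$ and $0<\theta\le1$. Take $v=\theta u+t$ and integrate over $t>0$. This gives $\int(-\theta u-B)_+\MA(w)\le\theta F(\theta)$. Hence, whenever $0\le\mu_1\le\MA(w)$,
\begin{equation}\label{eq:barrier}
 \int(-u)\mu_1\le\frac B\theta\int\mu_1+F(\theta).
\end{equation}

\textbf{Two barriers.} Let $w_0=-\langle Z\rangle^{-1}$. Since $(\nabla^2|Z|^2)^\sharp=\frac32\Id$ and $(Z\otimes Z)^\sharp\le\frac14|Z|^2\Id$,
\[
 (\nabla^2w_0)^\sharp\ge\tfrac34\langle Z\rangle^{-5}\Id .
\]
Next let $B=C_1L$ with $C_1$ large, and let $w_2=\log\big(r^2(|P|^2+r^2)/B^2\big)-4$. The value of $(\nabla^2w_2)^\sharp$ at $v=\sum v_\alpha e_\alpha$ is the sum of the Levi forms of $w_2$, as a function of $P_1+iP_2$, at $v_1+iv_2$ and at $v_0+iv_3$. So it is positive, and it is $\gtrsim r^{-2}|v|^2$ on $\mathcal K$.

We have $w_2>Bw_0(rZ)+1$ on $\mathcal K$, and $w_2<Bw_0(rZ)-1$ for $B\le r|Z|\le2B$. Let $w_1$ be a regularized maximum of these two functions for $r|Z|\le2B$, and let $w_1=Bw_0(rZ)$ elsewhere. Then $-B\le w_1\le0$ and $(\nabla^2w_1)^\sharp\ge0$, and $(\nabla^2w_1)^\sharp\gtrsim r^{-2}\Id$ on $\mathcal K$.

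Cut off $w_0$ and $w_1$ smoothly in $\ell/4\le|Z|\le\ell/2$. The error in the Hessian is $O_r(\ell^{-3})$. So for large $\Gamma$ the multiples of these functions used below are admissible on the torus.

\textbf{The upper bounds.} Apply \eqref{eq:barrier} with $w=Cr^{1/m}w_0$, and use \eqref{eq:equiv}:
\begin{equation}\label{eq:tail}
 \int(-u)\cW\lesssim\theta^{-1}r^q+\theta\cI+o(1).
\end{equation}
In (b), the values $\rho\le r^{8m}$ are absorbed by $\cW$. There remain $O(L)$ dyadic levels $\rho\sim a$. Apply \eqref{eq:barrier} to each with $w=Ca^{1/m}w_1$, and sum:
\[
 \cI\lesssim\theta^{-1}\big(L\|\rho\|_q^q+r^q\big)+\theta L\cI+o(1).
\]
Taking $\theta$ to be a small multiple of $1/L$ proves (b).

For (c), test \eqref{eq:energy} for $\mu'$ with $v=\theta u$. Since $-E(\theta u)\le\theta F(\theta)$, we get $\int(-u)\bar\mu'\le\theta^{-1}\cF'+F(\theta)$. Multiply by $\Lambda$, take $\theta$ to be a small multiple of $1/\Lambda$, and add \eqref{eq:tail} with a small constant $\theta$.
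\end{proof}

\subsection{Comparison of radii}
Let $\cN(s)$ be the mean of $\int_{-2}^2\cos(\pi T/4)\cF(T,\tau)\dd T$ over the circle $|\tau|=s$.

\begin{lemma}[Radial comparison]\label{lem:radial}
Let $s_0\le1/2$, and suppose that the current is defined near $\{|T|\le2,\ s_0/2\le|\tau|\le2\}$. Then
\[
 \cN(s)\lesssim\log(1/s_0)\,\cN(s')+o(1),\qquad s,s'\in[s_0,3/2].
\]
\end{lemma}
\begin{proof}
After adding $o(1)(4-T^2)$, we may assume that $\cF$ is nonnegative and superharmonic. Integration by parts in $T$ gives $\cN''+s^{-1}\cN'\le(\pi/4)^2\cN$, since the boundary terms have the favorable sign. The Bessel function $b(s)=I_0(\pi s/4)$ solves the corresponding equation and is comparable to one. Hence $\cN/b$ is a nonnegative concave function of $\int ds/(sb^2)$. This variable ranges over an interval of length $O(\log(1/s_0))$, and $s'$ corresponds to a point at distance $\gtrsim1$ from both ends. The claim follows from concavity.
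\end{proof}

\section{The estimate for families of paraboloids}
Let $R\ge2$. Let $\phi_j$ be at most $R$ quadratic polynomials on $\R^m$, with coefficients bounded by $R$ and $\nabla^2\phi_j\ge R^{-1}\Id$. Put $|\xi|_j^2=\nabla^2\phi_j\,\xi\cdot\xi$. For each $j$, let $c$ range over a subset of $B(0,R)$ that is $1$-separated in $|\cdot|_j$.

\begin{theorem}[Many paraboloids at once]\label{thm:family}
Let $f_{j,c}$ be Schwartz functions with Fourier support in $\{|\xi-c|_j\le C_0,\ |\omega-\phi_j(\xi)|\le C_0\}$. Then
\[
 \Big\|\Big(\sum_j\Big|\sum_cf_{j,c}\Big|^2\Big)^{1/2}\Big\|_{p_n}
 \lesssim_{C_0}(\log R)^{C}
 \Big\|\Big(\sum_{j,c}|f_{j,c}|^2\Big)^{1/2}\Big\|_{p_n}.
\]
\end{theorem}

In this section $C$ denotes dimensional constants. Fix a smooth probability density $\beta$ on $\R^{3m}$, supported in $B(0,20)$ and bounded below on $B(0,10)$. Put $\beta_r=r^{-3m}\beta(\cdot/r)$. For a function $\rho$ on $\R^m$, let $\rho_r(X)$ be its mean on $B(X,r)$.

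\subsection{Positive averaging}
The next bound is the dual form of the Nikodym maximal estimate, a known consequence of \cite{OAI}. We include the short proof.

\begin{proposition}[Positive averaging]\label{prop:avg}
For box kernels $K_j$ of size $R$ and functions $g_j\ge0$,
\[
 \Big\|\sum_jK_j*g_j\Big\|_q\lesssim(\log R)^C\Big\|\sum_jg_j\Big\|_q .
\]
\end{proposition}
\begin{proof}
A box kernel is bounded by a summable combination of normalized indicators of dilates of one ellipsoid. By dilation invariance it suffices to treat that ellipsoid. Its normalized indicator is dominated by a convolution of $n$ normalized tubes of radius $1/R$, so it suffices to treat tubes. Sort these by dyadic length and by the nearest coordinate axis, and rescale. By H\"older's inequality along the tubes, we are reduced to
\begin{equation}\label{eq:transport}
 \int_{-1}^1\Big\|\sum_j(g_j)_r(\cdot-Tb_j)\Big\|_{L^q(\R^m)}^q\dd T
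 \lesssim L^3\Big\|\sum_jg_j\Big\|_{L^q(\R^m)}^q,\qquad |b_j|\le1 .
\end{equation}

We may assume that the $g_j$ are supported in a unit cube and that $\|\sum g_j\|_q=1$. Put
\[
 \mu_j=\big[g_j(X-Tb_j)\,\delta_0(P-\tau b_j)\big]*\beta_r .
\]
Then $(\mu_j,\mu_jb_j,\mu_j\sum_\alpha b_je_\alpha\otimes b_je_\alpha)$ is a current on all of $\R^3$. Let $\cF$ be the energy of the sum of these currents. We omit errors $o(1)$. Lemma~\ref{lem:size}(b) gives $\cF(0)\lesssim L^2$. By Lemma~\ref{lem:super} and the mean value inequality, $\cN(s)\lesssim L^2$ for some $s\in[1,3/2]$. Lemma~\ref{lem:radial} gives $\cN(r)\lesssim L^3$. Finally, Lemma~\ref{lem:size}(a) bounds the left side of \eqref{eq:transport} by a multiple of $\cN(r)$.
\end{proof}

\subsection{The Gaussian current of a Schr\"odinger wave}
For $g\in C_c^\infty(\R^m)$ define the entire function
\[
 \Psi(z,w)=\int e^{-i(z\cdot\xi-w|\xi|^2/2)}g(\xi)\dd\xi .
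\]
For $\tau\ne0$ put $\iota=\tau/s$, and write $P=y\iota+y'\qk\iota$ with $y,y'\in\R^m$. Evaluate $\Psi$ at $z=X+iy$, $w=T+is$, and put
\begin{equation}\label{eq:gauss}
 \mu=\frac{e^{-|P|^2/s}}{(\pi s)^m}|\Psi|^2
 =\frac1{(\pi s)^m}\left|\int e^{-i(X\cdot\xi-T|\xi|^2/2)}
 e^{-|P-\xi\tau|^2/(2s)}g(\xi)\dd\xi\right|^2 .
\end{equation}

\begin{lemma}[Gaussian current]\label{lem:gauss}
The function $\mu$ is the density of a current on $\{\tau\ne0\}$.
\end{lemma}
\begin{proof}
Where $\Psi\ne0$, write $\Xi=i\nabla_z\Psi/\Psi=a+ib$, and define
\[
 v=\frac12\Big(a+b\iota+\frac{y+y'\qk}s\Big),\qquad
 J=\mu v,\qquad S=\mu\sum_\alpha ve_\alpha\otimes ve_\alpha .
\]
Regard $\psi=(\pi s)^{-m/2}e^{-|P|^2/(2s)}\Psi$ as an element of $\R+\R\iota$. Then $\chi=v\psi$ extends smoothly across the zeros of $\Psi$ and is Schwartz in $Z$. So do $J=\chi\bar\psi$ and $S=\sum\chi e_\alpha\otimes\chi e_\alpha$. The third condition in \eqref{eq:current} holds with equality.

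Put $D_\alpha=\partial_\alpha+(ve_\alpha)\cdot\nabla$. It suffices to prove, where $\Psi\ne0$, that
\begin{equation}\label{eq:material}
 D_\alpha\log\mu=-\dv(ve_\alpha),\qquad \sum_\alpha(D_\alpha v)e_\alpha=0 .
\end{equation}
Indeed, the first identity is the first equation in \eqref{eq:current}. Together they give $\sum_\alpha\partial_\alpha(Je_\alpha)+\dv S=0$, whose divergence is the second equation.

Conjugation by $e^{\vartheta\qk}$ rotates $\tau$ and preserves the construction, so we may compute at $\iota=\qi$. There $v=v_0+v_1\qi+v_3\qk$, with
\[
 v_0=\tfrac12(a+y/s),\qquad v_1=\tfrac12b,\qquad v_3=\tfrac12y'/s .
\]
Put $\nu=v_0+iv_1$. At fixed $P$, the derivative $\partial_2$ sends $y,y',\iota$ to $y'/s,-y/s,\qj/s$. Using the Cauchy--Riemann equations for the last column, we find
\[
\begin{array}{c|ccccc}
 \alpha&D_\alpha w&D_\alpha z&D_\alpha y'&D_\alpha\iota&\dv(ve_\alpha)\\ \hline
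 0&1&\nu&0&0&\dv_Xa\\
 1&i&i\nu&v_3&0&m/s-\dv_Xb\\
 2&0&iv_3&v_0-y/s&\qj/s&0\\
 3&0&-v_3&-v_1&0&0
\end{array}
\]
The equation $\partial_w\Psi=-\frac i2\Delta_z\Psi$ reads $\partial_w\log\Psi=-\frac12\dv_z\Xi+\frac i2\Xi\cdot\Xi$. Hence $\log\mu$, as a function of $(T,s,X,y,y')$, has derivatives
\begin{gather*}
 \partial_T:\ -\dv_Xa-2a\cdot b,\qquad
 \partial_s:\ \dv_Xb-|a|^2+|b|^2-m/s+|P|^2/s^2,\\
 \nabla_X:\ 2b,\qquad \nabla_y:\ 2(a-y/s),\qquad \nabla_{y'}:\ -2y'/s .
\end{gather*}
Substituting the table gives the first identity in \eqref{eq:material}.

For the second, identify $i$ with $\qi$. In $\sum D_\alpha(a+b\iota)e_\alpha$, the terms $\alpha=0,1$ cancel because $\Xi$ is holomorphic. The derivatives of $\Xi$ in the terms $\alpha=2,3$ cancel because $\qi\qj=\qk$. Only the derivative of $\iota$ survives. The three parts of $2v$ therefore contribute
\begin{align*}
 \textstyle\sum D_\alpha(a+b\iota)e_\alpha&=-b/s,\\
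 \textstyle\sum D_\alpha(y/s)e_\alpha&=s^{-1}\big(v_1+(v_0-y/s)\qi+v_3\qj\big),\\
 \textstyle\sum D_\alpha(y'/s)\qk e_\alpha&=s^{-1}\big(v_1-(v_0-y/s)\qi-v_3\qj\big).
\end{align*}
Their sum is zero, since $2v_1=b$.
\end{proof}

\subsection{Coherent and diagonal currents}
\begin{lemma}[Free waves]\label{lem:free}
Let $g_{j,c}$ be smooth and supported in $\{|\xi-c|_j\le C_0\}$, with $\|g_{j,c}\|_{C^{10m}}\le1$. Put $u_{j,c}(x,t)=\int e^{-i(x\cdot\xi-t\phi_j(\xi))}g_{j,c}(\xi)\dd\xi$. For every fixed $A$,
\[
 \Big\|\Big(\sum_cu_{j,c}\Big)_j\Big\|_{L^{p_n}(|t|\le1)}
 \lesssim_{A,C_0}(\log R)^C\|(u_{j,c})\|_{L^{p_n}(|t|\le2)}+R^{-A}.
\]
\end{lemma}
\begin{proof}
Write $\phi_j(\xi)=\frac12|A_j\xi-\xi_j|^2+\text{const}$. In the variable $A_j\xi-\xi_j$, the centers $c$ become $1$-separated points $\eta_{j,c}$ of size at most $R^C$. Up to a unimodular factor independent of $c$, the wave $u_{j,c}(x,t)$ has the form $\Psi(A_j^{-T}x,t)$.

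Attach to $u_{j,c}$, and to $\sum_cu_{j,c}$, the current of Lemma~\ref{lem:gauss}. Transport it by $A_j^T$ as in \eqref{eq:push}, and convolve with $\beta_r$. Here $r=R^{-C_2}$, with $C_2$ large in terms of $A$. The \emph{coherent} current is the sum over $j$ of the currents of $\sum_cu_{j,c}$. The \emph{diagonal} current is the sum over $j$ and $c$ of the currents of $u_{j,c}$. Put
\[
 \rho^{\rm coh}=\sum_j\Big|\sum_cu_{j,c}\Big|^2,\qquad
 \rho^{\rm diag}=\sum_{j,c}|u_{j,c}|^2 .
\]
There are at most $R^C$ indices. For $|t|\le2$, both functions and their gradients are $O(R^C\langle x\rangle^{-20m})$.

\textbf{Radius one.} Let $s=1$. Before transport, the integral in \eqref{eq:gauss} for the piece $(j,c)$ is
\[
 O\big(R^C\langle X\rangle^{-10m}e^{-|P-\eta_{j,c}\tau|^2/4}\big).
\]
For fixed $j$ and $P$, only $O(L^m)$ centers satisfy $|P-\eta_{j,c}\tau|\le L$. Apply Cauchy--Schwarz to these. All other terms carry a factor $e^{-L^2/8}$, which beats every power of $r$. After transport, convolution and summation in $j$, we obtain
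\begin{equation}\label{eq:one}
 \mu^{\rm coh}\lesssim L^m\mu^{\rm diag}+\cW\qquad(s=1).
\end{equation}

\textbf{Small radius.} The mean value theorem gives
\[
 |\Psi(X+iy,T+is)|^2=|\Psi(X,T)|^2
 +O\big(R^C(|y|+s)e^{R^C|y|}\langle X\rangle^{-20m}\big).
\]
The Gaussian in \eqref{eq:gauss} is a probability density in $P$ of width $\sqrt s$, and $\beta_r$ has Lipschitz constant $O(r^{-3m-1})$. So for $s\le R^{-C}$ each of the two densities satisfies
\[
 |\mu-(\rho\otimes\delta_0)*\beta_r|\lesssim R^Cr^{-C}\sqrt s\,\langle Z\rangle^{-5m}.
\]
Choose $s_0=r^{C_3}$ so that the right side is at most $\cW$ at $s=s_0$. At this radius Lemma~\ref{lem:size}(a), with $\|\rho-\rho_r\|_q\lesssim rR^C$, and Lemma~\ref{lem:size}(b) give
\begin{equation}\label{eq:small}
 \|\rho^{\rm coh}(T)\|_q^q\lesssim\cF^{\rm coh}+rR^C,\qquad
 \cF^{\rm diag}\lesssim L^2\|\rho^{\rm diag}(T)\|_q^q+r,
\end{equation}
up to $o(1)$. In the second bound, the region $|X|>1/r$ is absorbed by $\cW$.

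\textbf{Comparison.} Use \eqref{eq:small}, Lemma~\ref{lem:radial} twice, and Lemma~\ref{lem:size}(c) with \eqref{eq:one}. Up to errors $O(rR^CL^C)+o(1)$,
\begin{align*}
 \int_{-1}^1\|\rho^{\rm coh}\|_q^q\dd T
 &\lesssim\cN^{\rm coh}(s_0)\lesssim L\,\cN^{\rm coh}(1)
 \lesssim L^{2m+1}\cN^{\rm diag}(1)\\
 &\lesssim L^{2m+2}\cN^{\rm diag}(s_0)
 \lesssim L^{2m+4}\int_{-2}^2\|\rho^{\rm diag}\|_q^q\dd T .
\end{align*}
Let $\ell\to\infty$ and take $p_n$-th roots.
\end{proof}

\subsection{Localization}
\begin{proof}[Proof of Theorem~\ref{thm:family}]
Take a Schwartz function with compact Fourier support and modulus at least one on the unit cube. Let $\chi$ be its value at $(x/R^5,t)$, and put $\widetilde\chi=\langle(x/R^5,t)\rangle^{-2n}$. Multiplication by $\chi$ only increases $C_0$. Therefore
\[
 \chi f_{j,c}=\int_{|\sigma|\lesssim1}e^{it\sigma}u_{j,c}^\sigma\dd\sigma,
\]
where $u^\sigma_{j,c}$ is the free wave with profile $\widehat{\chi f_{j,c}}(\xi,\phi_j(\xi)+\sigma)$. These profiles have $C^{10m}$ norm $O(R^CH)$, where $H=\|(\widetilde\chi f_{j,c})\|_{p_n}$.

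Let $U_j(t)$ be the propagator with symbol $e^{it\phi_j}$. Up to a constant,
\[
 u^\sigma_{j,c}(t)=\int e^{-i\sigma t'}U_j(t-t')(\chi f_{j,c})(t')\dd t'.
\]
On frequencies $|\xi-c|_j\lesssim1$, the kernel of $U_j(t)$ is bounded by
\[
 C\langle t\rangle^{n+1}|\det A_j|^{-1}\langle A_j^{-T}(x-t\nabla\phi_j(c))\rangle^{-n-1}.
\]
The decay of $\chi$ absorbs the powers of $\langle t-t'\rangle$. So for $|t|\le2$ we have $|u^\sigma_{j,c}|^2\lesssim K_{j,c}*|\widetilde\chi f_{j,c}|^2$, with box kernels of size $R^C$. Lemma~\ref{lem:free}, Proposition~\ref{prop:avg} and Minkowski's inequality in $\sigma$ now give
\[
 \Big\|\Big(\sum_c\chi f_{j,c}\Big)_j\Big\|_{L^{p_n}(|t|\le1)}\lesssim(\log R)^CH .
\]
Sum the $p_n$-th powers over all translates by $R^5\Z^m\times\Z$.
\end{proof}

\section{The flat decomposition of a convex graph}
In this section implied constants may depend on $\phi$ and $\eps$.

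\begin{proposition}[Flat decomposition]\label{prop:flat}
For small $\delta$ there is a smooth partition of unity $\{\fm_\nu\}$ on $\mathbb B$ with the following properties.
\begin{enumerate}
\item[(a)] Each $\fm_\nu$ is supported in an ellipsoid $B_\nu$ such that $B_\nu\cap\mathbb B$ is $\delta$-flat. An affine map $\Phi_\nu$, whose linear part and its inverse have norm $\delta^{-O(1)}$, takes a fixed ball onto $B_\nu$. Each derivative of order at least two of $\delta^{-1}\phi\circ\Phi_\nu$ is $O(1)$ on every fixed ball.
\item[(b)] A $\delta$-flat set meets $O(\delta^{-\eps})$ of the $B_\nu$.
\item[(c)] The operators $\fm_\nu(D_x)$ are uniformly bounded on every $L^p$. For functions $f_j$ on $\R^n$ with Fourier support in a fixed ball,
$\|(\fm_\nu(D_x)f_j)_{\nu,j}\|_{p_n}\lesssim\delta^{-\eps}\|(f_j)\|_{p_n}$.
\item[(d)] If $\widehat f$ is supported in $\{\xi\in\mathbb B,\ |\omega-\phi(\xi)|\le\delta\}$ and $f_\nu=\fm_\nu(D_x)f$, then
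\[
 \|f\|_{p_n}\lesssim\delta^{-\eps}\|(f_\nu)\|_{p_n},\qquad
 \|f\|_{p_n^*}\lesssim\delta^{-\eps}\Big(\sum_\nu\|f_\nu\|_{p_n^*}^2\Big)^{1/2}.
\]
\end{enumerate}
\end{proposition}

Fix an integer $d\ge2+8m^2/\eps$, and put $\kappa=\delta^{1/d}$. The construction has $d$ stages, so constants may deteriorate at each stage. A \emph{lattice partition at scale $\varrho$} is a smooth partition of unity of the form $\sum_c\beta(\varrho^{-1}\cdot-c)=1$ with $\beta\in C_c^\infty$.

\subsection{Cells}
Start with a lattice partition at scale $\kappa^2$, keeping the pieces that meet $\mathbb B$. These are the $O(\kappa^{-2m})$ \emph{roots}. For the root centered at $\xi_0$, let $\varphi$ be the Taylor polynomial of $\phi$ of degree $d$ at $\xi_0$, plus $\kappa^{d-2}|\xi-\xi_0|^2$. On $B(\xi_0,\kappa)$ the polynomial $\varphi$ is convex. There $\phi-\varphi$ is $O(\delta)$, together with each derivative in the variable $(\xi-\xi_0)/\kappa$. All descendants of this root use this $\varphi$.

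A \emph{cell of rank $k$ and level $h$} consists of a multiplier $\fm$ and an affine bijection $\Phi(\eta,\zeta)$ from $\R^k\times\R^{m-k}$ to $\R^m$. With $\psi=h^{-1}\varphi\circ\Phi$, we require:
\begin{enumerate}
\item[(i)] $\fm\circ\Phi$ is supported in a ball of radius $O(1)$ about the origin, and $\nabla^2\psi=O(1)$ there;
\item[(ii)] on a ball of radius $\gtrsim\kappa^{-1}$ about the origin, $\psi$ is convex and $\nabla_\eta^2\psi=\Id+O(\kappa^2)$.
\end{enumerate}
A root is a cell of rank $0$ and level $1$, with $\Phi(\zeta)=\xi_0+\kappa^2\zeta$.

\begin{lemma}[Separation of variables]\label{lem:split}
After a bounded shear $(\eta,\zeta)\mapsto(\eta-A\zeta,\zeta)$, which preserves {\rm(i)} and {\rm(ii)},
\begin{equation}\label{eq:split}
 \psi(\eta,\zeta)=\tfrac12|\eta|^2+g(\zeta)+\text{\rm affine}+O(\kappa),
 \qquad g(\zeta)=\psi(0,\zeta).
\end{equation}
The error is a polynomial with coefficients $O(\kappa)$.
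\end{lemma}
\begin{proof}
By (ii),
\[
 \psi=\psi(0,\zeta)+\eta\cdot G(\zeta)+\tfrac12|\eta|^2+\mathcal R,\qquad
 |\mathcal R|\lesssim\kappa^2|\eta|^2
\]
on the large ball, where $G=\nabla_\eta\psi(0,\cdot)$. For fixed $|\eta|\le c\kappa^{-1}$, the polynomial $\mathcal R(\eta,\cdot)$ is $O(1)$ on the unit ball, and so is its Hessian. Convexity in $\zeta$ therefore gives
\[
 \sum_l\eta_l\nabla^2G_l(\zeta)\ge-C\,\Id
 \qquad(|\eta|\le c\kappa^{-1},\ |\zeta|\le1).
\]
Using both signs of $\eta$, we conclude that $\nabla^2G=O(\kappa)$. Thus $G(\zeta)=G(0)+A\zeta+O(\kappa)$, and $A=O(1)$ by (i). Complete the square.
\end{proof}

\subsection{The two kinds of children}
Use the coordinates of Lemma~\ref{lem:split}. Let $C_1$ be the radius in (i), take $C_2$ large, and put
\[
 \mathcal Z=\{|\zeta|\le C_1:\|\nabla^2g(\zeta)\|\le C_2\kappa\}.
\]

\begin{lemma}[The almost flat set]\label{lem:cover}
The set $\mathcal Z$ is covered by $O(1)$ ellipsoids $\mathcal E_i$. Each contains a ball of radius $\kappa$ and lies in a fixed ball. On every fixed dilate of $\mathcal E_i$, the function $g$ is within $O(\kappa)$ of an affine function.
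\end{lemma}
\begin{proof}
Apply External input~\ref{in:Yomdin} to each component of $\nabla g$. This splits $\mathcal Z$ into $O(1)$ sets $\mathcal Z_i$ on which $\nabla g$ varies by $O(\kappa)$. Choose $\zeta_i\in\mathcal Z_i$, and let $g_i$ be $g$ minus its tangent function at $\zeta_i$. By convexity, on $\mathcal Z_i$ we have
\[
 0\le g_i(\zeta)\le(\nabla g(\zeta)-\nabla g(\zeta_i))\cdot(\zeta-\zeta_i)\lesssim\kappa .
\]
Since $g_i$ is Lipschitz, the convex set $\{|\zeta|\le C_1+1:g_i\le C\kappa\}$ contains the $\kappa$-neighborhood of $\mathcal Z_i$. By John's theorem it lies between an ellipsoid $\mathcal E_i$ and its concentric copy $m^{-1}\mathcal E_i$. The polynomial $g_i$ is $O(\kappa)$ on the smaller ellipsoid, hence on every fixed dilate.
\end{proof}

Let $T_i$ be an affine map of the unit ball onto $\mathcal E_i$. Take bumps $\chi_i(\zeta)$ adapted to $2\mathcal E_i$ and equal to one near $\mathcal E_i$. Put
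\[
 \widetilde\chi_i=\chi_i\prod_{i'<i}(1-\chi_{i'}),\qquad
 \chi_0=\prod_i(1-\chi_i),
\]
so that $\chi_0+\sum\widetilde\chi_i=1$. If $k=m$, there is a single $\widetilde\chi_i=1$, and $\chi_0=0$. Below we keep only nonzero multipliers.

\textbf{Free children.} Split $\fm\widetilde\chi_i$ by a lattice partition in $\eta$ at scale $\sqrt\kappa$. Give the piece $c\in\Z^k$ rank $k$, level $\kappa h$, and coordinates
\[
 \Phi\big(\sqrt\kappa(\eta+c),\,T_i\zeta\big).
\]
Condition (i) follows from \eqref{eq:split} and Lemma~\ref{lem:cover}. Condition (ii) is inherited, because the change of coordinates is bounded and the normalized Hessian in $\eta$ is unchanged.

\textbf{Paid children.} Split $\fm\chi_0$ by a lattice partition in all variables at scale $\kappa^5$. There are at most $N=O(\kappa^{-5m})$ pieces. Choose a point $z_0=(\eta_0,\zeta_0)$ in the support of a piece. Since $\zeta_0\notin\mathcal Z$, some unit vector $w$ has $\nabla^2g(\zeta_0)w\cdot w>C_2\kappa$. Let $Q$ be the restriction of $\nabla^2\psi(z_0)$ to $W=\R^k\oplus\R w$. By \eqref{eq:split}, $\kappa\Id\le Q\lesssim\Id$ if $C_2$ is large. Give this piece rank $k+1$, level $\kappa^{10}h$, and coordinates
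\[
 \Phi\big(z_0+\kappa^5(Q^{-1/2}\eta'+\zeta')\big),\qquad \eta'\in W,\quad\zeta'\in W^\perp .
\]
The ball of radius $\kappa^{-1}$ in these coordinates lies in $B(z_0,\kappa^3)$. There $\nabla^2\psi$ varies by $O(\kappa^3)=O(\kappa^2Q)$, which gives (ii). The two diagonal blocks of the new Hessian are $O(1)$, and that Hessian is positive semidefinite. This gives (i).

At stage $l=0,\dots,d-1$, replace every current cell of level $\kappa^l$ by its children, and leave the others alone. The cells that remain have level at most $\delta$. Their multipliers are the $\fm_\nu$. Each coordinate change has norm $O(1)$ and inverse of norm $O(\kappa^{-5})$, and there are $\delta^{-O(1)}$ cells.

\subsection{Proof of Proposition~\ref{prop:flat}}
Property (a) follows from (i) and the bounds on $\phi-\varphi$, except that we obtain $C\delta$-flatness. To remove the constant, run the construction at $\delta/C$. Every argument below tolerates fixed multiples of $\delta$.

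For (b), note that $B_\nu$ lies in a fixed dilate of each of its ancestors. Consider a cell of level $h\ge\delta/\kappa$ and one index $i$. In its coordinates, intersect a $\delta$-flat set with $\{|\eta|\le C,\ \zeta\in C\mathcal E_i\}$. On this convex set $\psi$ is within $O(\kappa)$ of an affine function. By \eqref{eq:split} and Lemma~\ref{lem:cover}, so is $|\eta|^2/2$. The set therefore has diameter $O(\sqrt\kappa)$ in $\eta$, and it meets the dilates of only $O(1)$ free children. There are at most $N$ paid children, and their rank is higher. By induction the flat set meets $O(N^{m-k})$ final descendants of a cell of rank $k$. The total is $O(\kappa^{-2m}N^m)=O(\delta^{-\eps})$.

For (c), each $\fm_\nu$ is a product of $O(1)$ factors of the form $\chi$ or $1-\chi$, where $\chi$ is an adapted bump in some of the variables. This gives the uniform bound. To pass from one stage to the next, we apply $O(1)$ such factors and one lattice partition to each function. Complete each factor by a bump in the missing variables, equal to one on the Fourier support. Then \eqref{eq:lattice} and Proposition~\ref{prop:avg} show that each stage costs a power of $\log(1/\delta)$ in $L^{p_n}(\ell^2)$.

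For (d), write $f_\nu=\fm_\nu(D_x)f$ for cells at any stage, and let $k(\nu)$ be the rank. Let
\[
 \mathcal S_l=\big\|(N^{k(\nu)/2}f_\nu)_\nu\big\|_{p_n},
\]
where $\nu$ runs over the cells present before stage $l$. Cauchy--Schwarz gives $\|f\|_{p_n}\lesssim\kappa^{-m}\mathcal S_0$. For a cell subdivided at stage $l$,
\begin{equation}\label{eq:step}
 |f_\nu|^2\lesssim\sum_i\Big|\sum_cf_{\nu,i,c}\Big|^2+N\sum_{\nu'\text{ paid}}|f_{\nu'}|^2 .
\end{equation}
The factor $N$ is absorbed by the increase in rank.

For the first sum, take $j=(\nu,i)$. On the support of $\fm_\nu\widetilde\chi_i$, Lemmas~\ref{lem:split} and~\ref{lem:cover} give
\begin{equation}\label{eq:quadric}
 \kappa^{-l-1}\phi=\frac{|\eta|^2}{2\kappa}+\frac{|T_i^{-1}\zeta|^2}2+\text{affine}+O(1).
\end{equation}
We used $\delta\le\kappa^{l+1}$, and we inserted the second term, which is $O(1)$, to make the quadratic definite. Call this quadratic $\phi_j$. The free children have bounded diameter and $1$-separated centers in $|\cdot|_j$. After the common dilation $\omega\mapsto\kappa^{-l-1}\omega$, Theorem~\ref{thm:family} applies to all pairs $(\nu,i)$ at once, with $R=\delta^{-O(1)}$. Hence $\mathcal S_l\lesssim(\log(1/\delta))^C\mathcal S_{l+1}$, and
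\[
 \|f\|_{p_n}\lesssim\kappa^{-m}N^{m/2}(\log(1/\delta))^{Cd}\|(f_\nu)\|_{p_n}.
\]
This is the first inequality in (d).

For the second, use $\sum_\nu N^{k(\nu)}\|f_\nu\|_{p_n^*}^2$ in place of $\mathcal S_l^2$. By \eqref{eq:quadric} and an affine change of variables, External input~\ref{in:BD} applies to each inner sum in \eqref{eq:step}. Each stage then costs an arbitrarily small power of $\kappa$. \qed

\section{Square functions and Bochner--Riesz means}
\begin{proof}[Proof of Theorem~\ref{thm:SF}]
If $\delta$ is bounded below, then $\mathbb B$ is covered by $O(1)$ flat sets and the family has $O(M)$ members. Cauchy--Schwarz then suffices. For small $\delta$, the sets $B_\nu\cap\mathbb B$ form the required cover, by Proposition~\ref{prop:flat}(a) and (b).

Put $f=\sum f_\theta$. Each $B_\nu$ meets at most $M$ of the $\theta$, so
\[
 |\fm_\nu(D_x)f|^2\le M\sum_\theta|\fm_\nu(D_x)f_\theta|^2 .
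\]
Parts (d) and (c) now give \eqref{eq:SF}. For \eqref{eq:dec}, use (d), the same inequality in $L^{p_n^*}$, and the uniform bound in (c). By (b), each $\theta$ occurs for $O(\delta^{-\eps})$ values of $\nu$. Finally, rename $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BR}]
Away from $\partial\Omega$ the multiplier has an integrable kernel. Near the origin this follows from a dyadic decomposition, since the multiplier is $1$ plus a symbol of order one. Near a boundary point, after an affine change of variables, $1-\rho_\Omega$ is a smooth positive multiple of $\omega-\phi(\xi)$, with $\phi$ smooth and convex. It therefore suffices to sum $\delta^\lambda S_\delta$ over dyadic $\delta$, where $S_\delta$ has symbol
\[
 a(\xi,\omega)\,b\Big(\frac{\omega-\phi(\xi)}\delta\Big),\qquad
 a\in C_c^\infty(\mathbb B\times\R),\quad b\in C_c^\infty((0,1)).
\]
Put $f_\nu=\fm_\nu(D_x)a(D)f$. By Proposition~\ref{prop:flat}(a), on the Fourier support of $f_\nu$ the second factor agrees with a bump adapted to a box. Thus \eqref{eq:lattice} gives $|\fm_\nu(D_x)S_\delta f|^2\lesssim K_\nu*|f_\nu|^2$. Apply Proposition~\ref{prop:flat}(d), Proposition~\ref{prop:avg} and Proposition~\ref{prop:flat}(c), in that order:
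\[
 \|S_\delta f\|_{p_n}\lesssim\delta^{-\eps}\|(\fm_\nu(D_x)S_\delta f)\|_{p_n}
 \lesssim\delta^{-2\eps}\|(f_\nu)\|_{p_n}\lesssim\delta^{-3\eps}\|f\|_{p_n}.
\]

The kernel $k_\delta$ of $S_\delta$ satisfies $\|\langle\delta x\rangle^nk_\delta\|_2\lesssim\delta^{1/2}$ by Plancherel. Hence $\|k_\delta\|_1\lesssim\delta^{-(n-1)/2}$. Interpolating with this bound and with the $L^2$ bound, and then using duality, we get
\[
 \|S_\delta\|_{L^p\to L^p}\lesssim\delta^{-\eps-\max\{0,\,n|1/p-1/2|-1/2\}}
\]
for every $\eps>0$. The sum converges under \eqref{eq:range}.
\end{proof}

\section{Sharpness of the range}
\begin{proposition}[Necessary condition]
Let $\Omega$ be as in Theorem~\ref{thm:BR}, and let $\lambda>0$. If $(1-\rho_\Omega)_+^\lambda$ is a multiplier on $L^p$, then \eqref{eq:range} holds.
\end{proposition}
\begin{proof}
This is the argument of Herz \cite{He}. By duality assume $p\le2$. At a point of $\partial\Omega$ farthest from the origin, all principal curvatures are positive. Cut off the multiplier smoothly near that point. The resulting kernel must lie in $L^p$. By stationary phase it is comparable to $|x|^{-(n+1)/2-\lambda}$ for large $x$ in an open cone. Hence $p((n+1)/2+\lambda)>n$.
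\end{proof}

\begin{remark}[Scope]
Smoothness enters through the polynomial approximation. Convexity enters in Lemmas~\ref{lem:split} and~\ref{lem:cover}, and in the signs of Lemma~\ref{lem:gauss}. We make no claim about nonsmooth convex bodies in $\R^n$ for $n\ge3$, about indefinite hypersurfaces, or about weak-type bounds at the critical order.
\end{remark}

\section{Acknowledgements}
This article, including its proofs, was produced by an AI system.

\begin{thebibliography}{99}
\bibitem{Al03} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003), 1--35.
\bibitem{Al13} S. Alesker, \emph{Solvability of the quaternionic Monge--Amp\`ere equation on compact manifolds with a flat hyperK\"ahler metric}, Adv. Math. 241 (2013), 192--219.
\bibitem{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013), 179--245.
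\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.
\bibitem{BDK} J. Bourgain, C. Demeter and D. Kemp, \emph{Decouplings for real analytic surfaces of revolution}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2256, Springer, 2020.
\bibitem{CS} L. Carleson and P. Sj\"olin, \emph{Oscillatory integrals and a multiplier problem for the disc}, Studia Math. 44 (1972), 287--299.
\bibitem{Co} A. C\'ordoba, \emph{A note on Bochner--Riesz operators}, Duke Math. J. 46 (1979), 505--511.
\bibitem{GHI} L. Guth, J. Hickman and M. Iliopoulou, \emph{Sharp estimates for oscillatory integral operators via polynomial partitioning}, Acta Math. 223 (2019), 251--376.
\bibitem{GMO} L. Guth, D. Maldague and C. Oh, \emph{$\ell^2$ decoupling theorem for surfaces in $\R^3$}, arXiv:2403.18431.
\bibitem{He} C. Herz, \emph{On the mean inversion of Fourier and Hankel transforms}, Proc. Nat. Acad. Sci. USA 40 (1954), 996--999.
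\bibitem{LY} J. Li and T. Yang, \emph{Decoupling for smooth surfaces in $\R^3$}, arXiv:2110.08441.
\bibitem{OAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, manuscript, October 25, 2026.
\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007), 61--103.
\bibitem{SZ} A. Seeger and S. Ziesler, \emph{Riesz means associated with convex domains in the plane}, Math. Z. 236 (2001), 643--676.
\bibitem{Sj} P. Sj\"olin, \emph{Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$}, Studia Math. 51 (1974), 169--182.
\bibitem{Te} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.
\bibitem{Wang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.
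\bibitem{Yo} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}
\end{document}
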